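\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\O{\mathcal O}
\def\A{\mathcal A}
\def\HH{\mathcal H^1}
\def\I{\mathcal I}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\div{\mathrm{div}\,}
\def\dist{\mathrm{dist}\,}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Oscillating Dirichlet data in stationary ergodic media]{Homogenization of the Dirichlet problem with oscillating boundary data for elliptic systems with stationary ergodic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a bounded Lipschitz domain $\O\subset\R^d$, a symmetric elliptic system $\div A(x/\eps)\nabla u_\eps=0$ with the boundary condition $u_\eps=g(x,x/\eps)$ is studied. The coefficients and the data are stationary ergodic random fields in the fast variable. The coefficients are only measurable, and no mixing is required. It is proved that $u_\eps$ converges in mean to the solution of the effective system with deterministic boundary data, provided that the normal to $\partial\O$ avoids a certain countable set of directions almost everywhere. This proviso holds in every strictly convex domain, and for mixing media it holds in every Lipschitz domain. The proof combines a duality argument with an estimate for the energy of solutions in a boundary strip, which follows from stationarity alone. When the correctors are stationary, the term of order $\eps$ in the asymptotics of the solutions and of the simple eigenvalues of the usual Dirichlet problem is found.
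\end{abstract}

\maketitle

\section*{Introduction}

The subject of the paper is the boundary layer in homogenization of random elliptic operators. For the general theory we refer to the books [BeLPa], [ZhKO], [ArKuM].

\smallskip\noindent\textbf{0.1. Oscillating Dirichlet data in periodic media.}
Consider the problem
$$
-\div A(x/\eps)\nabla u_\eps=0\ \text{ in }\O,\qquad u_\eps(x)=g(x,x/\eps)\ \text{ on }\partial\O.
\eqno(0.1)
$$
It describes the discrepancy which the two-scale expansion leaves at the boundary. Its limit therefore enters the term of order $\eps$ in the usual Dirichlet problem. The $H^1$-norm of $u_\eps$ is typically of order $\eps^{-1/2}$, and the limit boundary data are, in general, different from the mean value of $g$.

For periodic $A$ and $g$ the question goes back to [BeLPa]. Polygonal domains and half-spaces were treated in [MoV], [AlAm], [GVM1], [Pr]. D.~G\'erard-Varet and N.~Masmoudi [GVM2] solved the problem for smooth coefficients in smooth uniformly convex domains. Their error estimates were improved in [ArKuMPr] and [SZ1] and extended to domains of finite type in [Z]. In general smooth domains the convergence may be arbitrarily slow [Ale].

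\smallskip\noindent\textbf{0.2. Random media.}
If the boundary data do not oscillate, stationarity and ergodicity suffice for homogenization. This is the theorem of S.~M.~Kozlov [Ko] and of G.~Papanicolaou and S.~R.~S.~Varadhan [PaV]. It is natural to ask whether the same assumptions suffice for (0.1).

The results known to us need quantitative hypotheses. Random boundary data for non-oscillating nonlinear operators were homogenized in [FeKiSo] under assumptions which imply concentration of measure. For random coefficients, correctors adapted to a half-space were constructed in [FiR] under a quantified sublinearity condition. Estimates for boundary layer correctors and boundary regularity in the quantitative theory can be found in [BFJR1,2]. As far as we know, for stationary ergodic $A$ and $g$ the question has remained open, even for one equation in a ball.

\smallskip\noindent\textbf{0.3. Main results.}
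We answer this question for symmetric systems with measurable coefficients in Lipschitz domains. Call a direction $n$ \textit{ergodic} if the shifts along the hyperplane $n^\perp$ act ergodically. All directions except countably many are ergodic. For each of them we construct a linear averaging operation $f\mapsto[f]_n$ on stationary fields. Suppose that the normal $n(x)$ is ergodic for almost every $x\in\partial\O$. Let $u_0$ be the solution of the effective system with the boundary data $[g(x,\cdot)]_{n(x)}$. We prove that
$$
\E\,\|u_\eps-u_0\|_{L_2(\O')}\to0,\qquad\eps\to0,
\eqno(0.2)
$$
for every strictly interior subdomain $\O'$. Under a moment condition on $g$ one can take $\O'=\O$. The condition on the normal cannot be omitted.

The main tool is the estimate
$$
\int_{\O_h}|\nabla v|^2\,dx\le N\,h\int_\O|\nabla v|^2\,dx,\qquad\E N\le C.
\eqno(0.3)
$$
Here $\O_h$ is the boundary strip of width $h$, and $v\in H^1_0(\O)$ is any solution of $\div A(x/\eps)\nabla v=0$ in a fixed neighborhood of $\partial\O$. The random variable $N$ does not depend on $v$, and $C$ depends on neither $h$ nor $\eps$.

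As an application, for media with stationary correctors we identify the term of order $\eps$ for the solutions and the simple eigenvalues of the usual Dirichlet problem.

Symmetry of the coefficients is essential for the proof. We do not assert almost sure convergence in (0.2).

\smallskip\noindent\textbf{0.4. The method} starts from the duality argument of T.~A.~Suslina [Su2] (see also [Su1]). There a sharp $L_2$-bound for the boundary layer is obtained by pairing it with the solution $v_\eps$ of the adjoint problem. The pairing reduces to an integral over $\O_\eps$, and the factor containing $v_\eps$ contributes $\eps^{1/2}$. For (0.1) this reduction reads
$$
(u_\eps,F)_{L_2(\O)}=-\int_{\O_\eps}\langle A(x/\eps)\nabla v_\eps,\nabla\phi_\eps\rangle\,dx,
\eqno(0.4)
$$
where $F$ is supported inside $\O$, and $\phi_\eps$ is the function $g(x,x/\eps)$ cut off outside $\O_\eps$. We use (0.4) both to bound $u_\eps$ and to find its limit.

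In [Su2] the factor $\eps^{1/2}$ comes from an $H^1$-approximation of $v_\eps$. In a general ergodic medium no rate of approximation is available, and (0.3) takes its place. To prove (0.3), we move the boundary inward by steps of length $h$. The corresponding increments of a solution are orthogonal in the energy space, so (0.3) holds for an average position of the boundary. By stationarity, all positions are equivalent. We then pass to the limit in (0.4) and identify this limit by a Liouville theorem in a half-space, which is also deduced from the strip estimate.

Several other ingredients have known sources. Invariance in a transversal direction underlies the Rellich estimates of [JeKe] and, for periodic coefficients, of [KeS]; see also [SZ2] for the periodic case. Iteration of the Caccioppoli inequality was used to bound widths of spaces of solutions in [BebH] and [BabLi]. Our passage to the limit is a boundary version of two-scale convergence in the mean [BoMiW] and of stochastic unfolding [NeV].

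\smallskip\noindent\textbf{0.5. Plan of the paper.}
The operators are introduced in \S1. In \S2 we describe the boundary value problems. The main results are stated in \S3. The strip estimate is proved in \S4, the half-space problem is solved in \S5, and (0.2) is proved in \S6. Stationary correctors are treated in \S7.

\smallskip\noindent\textbf{0.6. Notation.}
Throughout, $d\ge2$, $x=(x',x_d)$, and $B_R$ is the ball $\{|y|<R\}$. Unknown functions take values in $\R^m$, which we omit in the notation for function spaces. Their gradients are $(m\times d)$-matrices. By $\langle\cdot,\cdot\rangle$ we denote the Euclidean inner product of vectors or matrices, and by $e_1,\dots,e_d$ the coordinate vectors. The symbol $\E$ stands for expectation and $dS$ for surface measure. Constants $C$ may change from line to line and never depend on $\eps$.

\section*{\S 1. Elliptic operators with stationary coefficients}

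\noindent\textbf{1.1. Stationary fields.}
Let $\Xi$ be a probability space with separable $L_2(\Xi)$. Let $\tau_y$, $y\in\R^d$, be a jointly measurable ergodic group of measure preserving transformations of $\Xi$. The unitary group $T_yf=f\circ\tau_y$ is strongly continuous in $L_2(\Xi)$. For a random variable $f$ we write
$$
f(y,\omega)=f(\tau_y\omega),\qquad f^\eps(x,\omega)=f(\tau_{x/\eps}\omega).
$$
Let $\HH$ be the space of all $f\in L_2(\Xi)$ for which $y\mapsto T_yf$ is of class $C^1$. The gradient of this map at $y=0$ is denoted by $Df$, and $\|f\|^2_{\HH}=\E(|f|^2+|Df|^2)$. Periodic and almost periodic fields with a uniformly distributed phase are particular cases.

\smallskip\noindent\textbf{1.2. The class of operators.}
Let $A(\omega)$ be a random symmetric linear operator in $\R^{m\times d}$ such that
$$
\lambda|\xi|^2\le\langle A\xi,\xi\rangle\le\lambda^{-1}|\xi|^2,\qquad\xi\in\R^{m\times d},
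\eqno(1.1)
$$
with a constant $\lambda>0$. We put $a_\eps[u,v]=\int\langle A^\eps\nabla u,\nabla v\rangle\,dx$, where the domain of integration will be clear from the context. A function $u\in H^1(U)$ is called \textit{$A^\eps$-harmonic} in an open set $U$ if $a_\eps[u,\varphi]=0$ for all $\varphi\in H^1_0(U)$.

\smallskip\noindent\textbf{1.3. The effective operator.}
We use the classical homogenization theorem in the following form; see [Ko], [PaV], and [ZhKO, Chapters 7 and 12]. Its proof by compensated compactness is the same for equations and for systems.

\smallskip\noindent\textbf{Theorem 1.1.} \textit{There is a constant nonrandom symmetric operator $A^0$ satisfying} (1.1) \textit{such that for almost every $\omega$ the following holds. If $U$ is a bounded open set, $\eps_k\to0$, $v_k\to v$ weakly in $H^1(U)$, and $\div A^{\eps_k}\nabla v_k$ does not depend on $k$, then $A^{\eps_k}\nabla v_k\to A^0\nabla v$ weakly in $L_2(U)$.}

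\smallskip\noindent\textbf{1.4. Ergodic directions.}
A unit vector $n$ is called \textit{ergodic} if every $f\in L_2(\Xi)$ invariant under all $T_z$ with $z\perp n$ is constant. The next fact goes back to [PuSh].

\smallskip\noindent\textbf{Lemma 1.2.} \textit{The set of nonergodic directions is at most countable.}

\smallskip\noindent\textbf{Proof.}
In the subspace of $L_2(\Xi)$ orthogonal to constants, consider the orthogonal projection onto the functions invariant under $n^\perp$. It is a strong limit of averages of the operators $T_z$, so the projections for different directions commute. If $n'\ne\pm n$, the range of their product consists of functions invariant under $n^\perp+n'^\perp=\R^d$. By ergodicity, this product is zero. A separable space contains at most countably many mutually orthogonal nonzero subspaces. $\ \bullet$

\section*{\S 2. The Dirichlet problem: preliminaries}

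\noindent\textbf{2.1. The domain.}
Fix Cartesian coordinates and a function $\psi$ on $\R^{d-1}$ with Lipschitz constant $\ell$. We put $t(x)=x_d-\psi(x')$, $I_r=(-r,r)^{d-1}$, and
$$
Q_r=\{x:\ x'\in I_r,\ 0<t(x)<r\},\qquad\wt Q_r=\{x:\ x'\in I_r,\ |t(x)|<r\}.
$$
The set $Q_r$ is called a \textit{box}. Its base is $\Sigma_r=\{x:\ x'\in I_r,\ t(x)=0\}$. The box is \textit{flat} if $\psi=0$. By $\mathcal Z(A^\eps;Q_r)$ we denote the set of $A^\eps$-harmonic functions in $Q_r$ with zero trace on $\Sigma_r$.

Let $\O\subset\R^d$ be a bounded Lipschitz domain, and let $\O_h=\{x\in\O:\ \dist(x,\partial\O)<h\}$. The \textit{inner} unit normal to $\partial\O$, or to the base of a box, is denoted by $n(x)$.

\smallskip\noindent\textbf{Condition 2.1.} \textit{The direction $n(x)$ is ergodic for almost every $x\in\partial\O$.}

\smallskip\noindent\textbf{Proposition 2.2.} \textit{Condition} 2.1 \textit{holds in each of the following cases}:

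$1^\circ$. \textit{the group $\tau_y$ is mixing};

$2^\circ$. \textit{the domain is strictly convex, or its boundary is real analytic}.

\noindent\textit{It also holds for almost every rotation of any bounded Lipschitz domain.}

\smallskip\noindent\textbf{Proof.}
In case $1^\circ$ we have $\E(f\,T_zf)\to(\E f)^2$ as $|z|\to\infty$, so every direction is ergodic. In general, by Lemma 1.2, the condition means that all atoms of the image of $dS$ under the map $n$ are ergodic. In case $2^\circ$ there are no atoms. In any case there are at most countably many, and the rotations taking one given direction to another form a null set. $\ \bullet$

\smallskip\noindent\textbf{2.2. Statement of the problem.}
Let $g\in C^1(\R^d;\HH)$ be $\R^m$-valued. We put $g^\eps(x)=T_{x/\eps}g(x)$, that is, $g^\eps(x,\omega)=g(x,\tau_{x/\eps}\omega)$. Then $g^\eps\in L_2(\Xi;H^1(\O))$ and
$$
\nabla g^\eps=(\nabla_xg)^\eps+\eps^{-1}(Dg)^\eps.
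$$
The precise form of (0.1) is
$$
u_\eps-g^\eps\in H^1_0(\O),\qquad a_\eps[u_\eps,\varphi]=0\quad\text{for all }\varphi\in H^1_0(\O).
\eqno(2.1)
$$
This problem has a unique solution for almost every $\omega$. The next assumption is needed only for convergence up to the boundary.

\smallskip\noindent\textbf{Condition 2.3.} \textit{There are $p>2(d-1)$ and a random variable $G$ such that $\E\|G(\cdot,\omega)\|^p_{L_2(B_1)}<\infty$ and, for each $x\in\O$, almost surely $|g(x)|+|\nabla_xg(x)|+|Dg(x)|\le G$.}

\smallskip\noindent\textbf{2.3. Stationary solutions in a half-space.}
Let $n$ be a unit vector, and let $\mathbb H_n=\{y:\ \langle y,n\rangle>0\}$. The formula
$$
(U_zW)(y,\omega)=W(y+z,\tau_{-z}\omega)
$$
defines a strongly continuous unitary group in $L_2(\R^d\times\Xi)$. We apply it also to locally integrable functions. Let $\mathcal S(n)$ be the set of functions $W(y,\omega)$ which belong to $L_2(\Xi;H^1(B_R))$ for every $R$ and have two properties:

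(a) almost surely, $W=0$ outside $\mathbb H_n$ and $\div A(y,\omega)\nabla W=0$ in $\mathbb H_n$;

(b) $U_zW=W$ for all $z\perp n$.

\noindent We put $\mathcal E_W(R)=R^{-d}\,\E\int_{B_R}|\nabla W|^2\,dy$ and consider the growth condition
$$
\liminf_{R\to\infty}\ \sum_{k=0}^\infty2^{-k}\mathcal E_W(2^kR)<\infty.
\eqno(2.2)
$$

Take coordinates with $e_d=n$. A locally integrable field with property (b) has the form $f_0(y_d,\tau_{(y',0)}\omega)$, so its expectation depends only on $y_d$. Let $\theta\in C_0^\infty(\R)$, $\theta(0)=1$. For $W\in\mathcal S(n)$ and $f\in\HH$ we define
$$
\I_n(W,f)=-\int_0^\infty\E\,\bigl\langle A\nabla W,\nabla\bigl(\theta(y_d)f(y,\omega)\bigr)\bigr\rangle\,dy_d.
\eqno(2.3)
$$
Formally, this is the mean value of $\langle(A\nabla W)n,f\rangle$ on $\partial\mathbb H_n$.

The number (2.3) does not depend on $\theta$. Indeed, let $\theta_0$ be the difference of two admissible functions, and let $\beta\in C_0^\infty(\R^{d-1})$, $\int\beta=1$. Test the equation for $W$ with $\beta(y')\theta_0(y_d)f$ and take the expectation. The term containing $\nabla\beta$ vanishes because $\int\nabla\beta\,dy'=0$. What remains is the required identity. Taking $\theta$ supported in $(-1,1)$, we see that
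$$
|\I_n(W,f)|\le C\,\mathcal E_W(2)^{1/2}\|f\|_{\HH}.
\eqno(2.4)
$$
The \textit{mean flux} $\Phi(W)\in\R^m$ is defined by $\langle\Phi(W),c\rangle=\I_n(W,c)$ for constant $c\in\R^m$.

\smallskip\noindent\textbf{2.4. The effective problem with $L_2$-data.}
Let $\A_\eps=-\div A^\eps\nabla$ and $\A^0=-\div A^0\nabla$ be the selfadjoint operators in $L_2(\O)$ with the zero Dirichlet condition. Let $F\in L_2(\O)$ and $v_0=(\A^0)^{-1}F$. By the Rellich--Ne\v cas theorem [McL, Theorem 4.24], there is $q_F\in L_2(\partial\O)$ such that $\|q_F\|_{L_2(\partial\O)}\le C\|F\|_{L_2(\O)}$ and
$$
\int_{\partial\O}\langle q_F,\varphi\rangle\,dS=(F,\varphi)_{L_2(\O)}-\int_\O\langle A^0\nabla v_0,\nabla\varphi\rangle\,dx,\qquad\varphi\in H^1(\O).
\eqno(2.5)
$$
For $g^0\in L_2(\partial\O)$, the solution of the problem
$$
-\div A^0\nabla u_0=0\ \text{ in }\O,\qquad u_0=g^0\ \text{ on }\partial\O
\eqno(2.6)
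$$
is understood as the unique function $u_0\in L_2(\O)$ satisfying
$$
(u_0,F)_{L_2(\O)}=\int_{\partial\O}\langle g^0,q_F\rangle\,dS,\qquad F\in L_2(\O).
\eqno(2.7)
$$
It solves the system in the sense of distributions and hence is smooth inside $\O$. For $g^0\in H^{1/2}(\partial\O)$ it is the usual weak solution.

\section*{\S 3. Main results}

\noindent\textbf{3.1. The strip estimate and the half-space problem.}
The first theorem does not use ergodicity.

\smallskip\noindent\textbf{Theorem 3.1.} \textit{Let $Q_{2r}$ be a box, let $\eps>0$, and let $0<h\le r$. There is a random variable $N\ge0$ such that almost surely}
$$
\frac1h\int_{Q_r\cap\{t<h\}}|\nabla w|^2\,dx\le\frac Nr\int_{Q_{2r}}|\nabla w|^2\,dx\quad\text{for all }w\in\mathcal Z(A^\eps;Q_{2r}),
\eqno(3.1)
$$
\textit{and $\E N\le C$. The constant $C$ depends only on $d$, $m$, $\lambda$, and $\ell$.}

\smallskip\noindent\textbf{Theorem 3.2.} \textit{Let $n$ be an ergodic direction, and let $q\in\R^m$. There is exactly one function $V_{n,q}\in\mathcal S(n)$ which satisfies} (2.2) \textit{and has mean flux $q$. It depends linearly on $q$, and}
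$$
\mathcal E_{V_{n,q}}(R)\le C|q|^2,\qquad R>0.
\eqno(3.2)
$$
\textit{For $f\in\HH$ define $[f]_n\in\R^m$ by}
$$
\langle[f]_n,q\rangle=\I_n(V_{n,q},f),\qquad q\in\R^m.
\eqno(3.3)
$$
\textit{Then $|[f]_n|\le C\|f\|_{\HH}$, and $n\mapsto[f]_n$ is continuous on the set of ergodic directions. The constants depend only on $d$, $m$, and $\lambda$.}

\smallskip\noindent\textbf{3.2. Homogenization of the problem (2.1).}
Under Condition 2.1 we define the effective boundary data by
$$
g^0(x)=[g(x)]_{n(x)},\qquad x\in\partial\O.
\eqno(3.4)
$$
By Theorem 3.2, this nonrandom function is measurable and bounded.

\smallskip\noindent\textbf{Theorem 3.3.} \textit{Suppose that the assumptions of Subsections} 1.1 \textit{and} 1.2 \textit{hold. Let $\O$ be a bounded Lipschitz domain satisfying Condition} 2.1, \textit{and let $g\in C^1(\R^d;\HH)$. Let $u_\eps$ solve} (2.1), \textit{and let $u_0$ solve} (2.6) \textit{with the data} (3.4). \textit{Then}
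$$
\lim_{\eps\to0}\E\,\|u_\eps-u_0\|_{L_2(\O')}=0
\eqno(3.5)
$$
\textit{for every strictly interior subdomain $\O'$. Under Condition} 2.3, \textit{relation} (3.5) \textit{holds also with $\O'=\O$.}

\smallskip\noindent\textbf{Remark 3.4.}
Without Condition 2.1 a nonrandom limit need not exist, even for the Laplacian. Suppose that $n$ is not ergodic and $\partial\O$ contains an open piece of $n^\perp$. By mollification, there is a nonconstant $f\in\HH$ invariant under $n^\perp$. Take $g(x)=\varphi(x)f$, where $\varphi|_{\partial\O}\ne0$ is supported in this piece. Then for every $\eps$ the solution $u_\eps$ is the harmonic extension of $\varphi$ multiplied by $f(\omega)$.

\section*{\S 4. Proof of Theorem 3.1}

\noindent\textbf{4.1. Reduction to a flat box.}
In Subsections 4.1--4.3 we allow more general coefficients. Let $\mathfrak A$ be the class of jointly measurable symmetric fields $A(x,\omega)$ which satisfy (1.1) with a fixed $\lambda$ and are stationary in the direction $e_d$. The latter means that $A(x+se_d,\omega)=A(x,\pi_s\omega)$ for some measure preserving maps $\pi_s$, $s\in\R$. This class is invariant under shifts and dilations of $x$. We write $a[u,v]=\int\langle A\nabla u,\nabla v\rangle\,dx$.

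For flat boxes and $0<h\le1$, let $N_h(A)$ be the least constant in the inequality
$$
\frac1h\int_{Q_1\cap\{x_d<h\}}|\nabla w|^2\,dx\le N_h(A)\int_{Q_2}|\nabla w|^2\,dx,\qquad w\in\mathcal Z(A;Q_2).
$$
Clearly, $N_h(A)\le h^{-1}$. It suffices to test this inequality on the solutions whose boundary values run over a countable dense set. Hence $N_h(A)$ is measurable. The same reasoning applies to the constant $\wt N_h(A)$ below. We shall prove that
$$
\E N_h(A)\le C(d,m,\lambda),\qquad A\in\mathfrak A,\quad0<h\le1.
\eqno(4.1)
$$

This implies Theorem 3.1. Indeed, the map $x\mapsto(x',t(x))$ flattens the box. It commutes with the shifts along $e_d$, and its Jacobi matrix depends only on $x'$. So it transforms $A^\eps$ into a field of class $\mathfrak A$ with an ellipticity constant depending only on $\lambda$ and $\ell$. A dilation then reduces $r$ to $1$.

We shall use the following identity, in which $\chi$ is a smooth scalar function:
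$$
\begin{aligned}
a[\chi w,\varphi]&=a[w,\chi\varphi]+\int b_\chi(w,\varphi)\,dx,\\
b_\chi(w,\varphi)&:=\langle A(w\otimes\nabla\chi),\nabla\varphi\rangle-\langle A\nabla w,\varphi\otimes\nabla\chi\rangle.
\end{aligned}
\eqno(4.2)
$$

\smallskip\noindent\textbf{4.2. Averaging over the position of the boundary.}
Let $\Pi_s=I_2\times(s,\infty)$, and let $0<h\le\rho\le1/4$. Denote by $\wt N_h(A)$ the least constant such that
$$
\frac1h\int_{I_2\times(0,h)}|\nabla v|^2\,dx\le\wt N_h(A)\int_{\Pi_0}|\nabla v|^2\,dx
$$
for all $v\in H^1_0(\Pi_0)$ which are $A$-harmonic in $I_2\times(0,4\rho)$.

\smallskip\noindent\textbf{Lemma 4.1.} \textit{For $A\in\mathfrak A$ we have $\E\wt N_h(A)\le C_\rho$, where $C_\rho$ depends only on $d$, $m$, $\lambda$, and $\rho$.}

\smallskip\noindent\textbf{Proof.}
We fix $\omega$ until the last step. Equip $H^1_0(\Pi_0)$ with the inner product $a[\cdot,\cdot]$. Here the symmetry of $A$ is used. For $s\ge0$, let $P_s$ be the orthogonal projection onto the subspace $H^1_0(\Pi_s)$. These subspaces decrease as $s$ grows.

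For $j=0,\dots,d$ put
$$
Z_j=I_2\times\{x_d:\ |x_d-3\rho|<\rho-j\rho/(2d)\}.
$$
Let $\mathfrak H_j$ be the closed subspace of $H^1(Z_j)$ formed by the $A$-harmonic functions vanishing on the lateral boundary. Let $R_j:\mathfrak H_j\to\mathfrak H_{j+1}$ be the restriction operator. The Caccioppoli inequality with a cut-off function of $x_d$ gives
$$
\|R_jv\|_{H^1(Z_{j+1})}\le C_\rho\|v\|_{L_2(Z_j)}.
$$
The $k$-th singular number of the embedding $H^1(Z_j)\subset L_2(Z_j)$ does not exceed $C_\rho k^{-1/d}$. By the minimax principle, the same holds for $R_j$. Thus, the norm of $R_j$ in the Schatten class $\mathfrak S_{2d}$ is at most $C_\rho$. By the H\"older inequality for these classes, the restriction operator $\mathfrak H_0\to\mathfrak H_d$ has Hilbert--Schmidt norm at most $C_\rho$.

Fix a smooth function $\chi(x_d)$ equal to $1$ for $x_d\le5\rho/2$ and to $0$ for $x_d\ge7\rho/2$. Define an operator $K:\mathfrak H_0\to H^1_0(\Pi_0)$ by
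$$
a[Kv,\varphi]=\int_{Z_d}b_\chi(v,\varphi)\,dx,\qquad\varphi\in H^1_0(\Pi_0).
$$
We have $\|Kv\|\le C_\rho\|v\|_{H^1(Z_d)}$. Therefore,
$$
\|K\|_{\mathfrak S_2}\le C_\rho.
\eqno(4.3)
$$

Now let $0\le s\le\rho$, and let $v\in H^1_0(\Pi_s)$ be $A$-harmonic in $I_2\times(s,s+4\rho)$. The restriction of $v$ to $Z_0$ belongs to $\mathfrak H_0$, and its norm is at most $C\|\nabla v\|_{L_2(\Pi_s)}$. For $\varphi\in H^1_0(\Pi_s)$ we have $a[v,\chi\varphi]=0$, and so $a[\chi v,\varphi]=a[Kv,\varphi]$ by (4.2). This means that $\chi v=P_sKv$. In the layer $s<x_d<s+h$ we have $\chi=1$ and $P_{s+h}Kv=0$. Hence $v=(P_s-P_{s+h})Kv$ in this layer, and
$$
\int_{I_2\times(s,s+h)}|\nabla v|^2\,dx\le C\|(P_s-P_{s+h})K\|^2_{\mathfrak S_2}\int_{\Pi_s}|\nabla v|^2\,dx.
$$
In other words,
$$
h\,\wt N_h\bigl(A(\cdot+se_d)\bigr)\le C\|(P_s-P_{s+h})K\|^2_{\mathfrak S_2}.
$$
The operator $K$ does not depend on $s$, and the projections $P_{kh}-P_{(k+1)h}$ are mutually orthogonal. Summing over $s=kh$ and using (4.3), we obtain
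$$
h\sum_{0\le k\le\rho/h}\wt N_h\bigl(A(\cdot+khe_d)\bigr)\le C_\rho.
$$
The sum has at least $\rho/h$ terms. By stationarity, each has expectation $\E\wt N_h(A)$. $\ \bullet$

\smallskip\noindent\textbf{4.3. Completion of the proof.}
Let $w\in\mathcal Z(A;Q_2)$. Fix $\chi\in C_0^\infty(\wt Q_2)$ equal to $1$ on $Q_{3/2}$. Then $\chi w\in H^1_0(\Pi_0)$, and by (4.2) we have $a[\chi w,\varphi]=\int b_\chi(w,\varphi)\,dx$ for $\varphi\in H^1_0(\Pi_0)$. Write $\chi w=w_1+w_2$, where $w_2\in H^1_0(\Pi_0)$ is defined by
$$
a[w_2,\varphi]=\int_{I_2\times(0,4\rho)}b_\chi(w,\varphi)\,dx,\qquad\varphi\in H^1_0(\Pi_0).
$$
Both $w$ and $\varphi$ vanish at $x_d=0$. So their $L_2$-norms in $I_2\times(0,4\rho)$ do not exceed $4\rho$ times the $L_2$-norms of their gradients. It follows that
$$
\|\nabla w_2\|_{L_2(\Pi_0)}\le C\rho\|\nabla w\|_{L_2(Q_2)},\qquad\|\nabla w_1\|_{L_2(\Pi_0)}\le C\|\nabla w\|_{L_2(Q_2)},
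\eqno(4.4)
$$
with $C$ independent of $\rho$.

The function $w_1$ is $A$-harmonic in $I_2\times(0,4\rho)$, so it is controlled by $\wt N_h(A)$. The function $w_2$ is $A$-harmonic in $Q_{3/2}$, because $\nabla\chi=0$ there. Divide $\Sigma_1$ into $4^{d-1}$ equal cubes with centers $z_i$. Then $z_i+Q_{1/2}\subset Q_{3/2}$. Hence $w_2(z_i+\cdot/4)\in\mathcal Z(A_i;Q_2)$, where $A_i=A(z_i+\cdot/4)\in\mathfrak A$. Since $w=w_1+w_2$ in $Q_1$, estimates (4.4) give
$$
N_h(A)\le C\wt N_h(A)+C\rho^2\sum_iN_{4h}(A_i),\qquad0<h\le\rho.
$$

Put $\nu(h)=\sup_{A\in\mathfrak A}\E N_h(A)\le h^{-1}$. Fix $\rho$ so small that $4^{d-1}C\rho^2\le1/2$. By Lemma 4.1,
$$
\nu(h)\le C_\rho+\tfrac12\nu(4h)\quad\text{for }h\le\rho,\qquad\nu(h)\le\rho^{-1}\quad\text{for }\rho<h\le1.
$$
Iteration gives $\nu(h)\le2C_\rho+\rho^{-1}$ for all $h$. This proves (4.1) and Theorem 3.1. $\ \bullet$

\smallskip\noindent\textbf{4.4. The estimate in the domain $\O$.}
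Since $\O$ is Lipschitz, there are $r_0,c_0\in(0,1)$ with the following property. For $r\le r_0$, the strip $\O_{c_0r}$ is covered by at most $Cr^{1-d}$ boxes $Q^i$ of size $r/2$ with bases on $\partial\O$. The doubled boxes $\widehat Q^i$ lie in $\O_r$ and have bounded overlap. In each $Q^i$ we have $2c_0t(x)\le\dist(x,\partial\O)$. Theorem 3.1 gives the following statement, which contains (0.3).

\smallskip\noindent\textbf{Corollary 4.2.} \textit{Let $r\le r_0$, $0<h\le c_0r$, and $\eps>0$. There are random variables $N_i$ with $\E N_i\le C(d,m,\lambda,\O)$ such that}
$$
\int_{Q^i\cap\O_h}|\nabla v|^2\,dx\le N_i\,\frac hr\int_{\widehat Q^i}|\nabla v|^2\,dx
\eqno(4.5)
$$
\textit{for all $v\in H^1_0(\O)$ which are $A^\eps$-harmonic in $\O_r$.}

\section*{\S 5. Proof of Theorem 3.2}

\noindent\textbf{5.1. Passage to the limit near the boundary.}
We return to the assumptions of \S1. The next statement will be used here for flat boxes and in \S6 for general boxes.

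\smallskip\noindent\textbf{Proposition 5.1.} \textit{Let $Q_{2r}$ be a box, and let $\eps$ run over a sequence tending to zero. Let $v_\eps\in\mathcal Z(A^\eps;Q_{2r})$ be random functions such that $\|\nabla v_\eps\|_{L_2(Q_{2r})}\le\kappa$ with a nonrandom $\kappa$. Suppose that $\E(A^\eps\nabla v_\eps)\to J$ weakly in $L_2(Q_{2r})$. Then there are a subsequence and a measurable family $W_x\in\mathcal S(n(x))$, defined for almost every $x\in\Sigma_{r/2}$, with the following properties.}

$1^\circ$. \textit{Almost every $W_x$ satisfies} (2.2), \textit{and}
$$
\int_{\Sigma_{r/2}}\mathcal E_{W_x}(R)\,dS\le C(d,m,\lambda,\ell)\,\kappa^2r^{-1},\qquad R>0.
\eqno(5.1)
$$

$2^\circ$. \textit{For every $g\in C^1(\R^d;\HH)$ with compact support in $\wt Q_{r/2}$,}
$$
-\E\,a_\eps[v_\eps,g^\eps]\to\int_{\Sigma_{r/2}}\I_{n(x)}(W_x,g(x))\,dS.
\eqno(5.2)
$$

$3^\circ$. \textit{For every nonrandom $\varphi\in C_0^1(\wt Q_{r/2})$,}
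$$
\int_{\Sigma_{r/2}}\langle\Phi(W_x),\varphi(x)\rangle\,dS=-\int_{Q_{2r}}\langle J,\nabla\varphi\rangle\,dx.
\eqno(5.3)
$$

\smallskip\noindent\textbf{Proof.}
Extend $v_\eps$ by zero to $\{t<0\}$. For $x'\in I_{r/2}$ put $X=X(x')=(x',\psi(x'))$ and
$$
W_\eps(x',y,\omega)=\eps^{-1}v_\eps(X+\eps y,\tau_{-X/\eps}\omega),\qquad t_\eps(x',y)=\eps^{-1}t(X+\eps y).
$$
For $y$ in a fixed ball these functions are defined when $\eps$ is small. As a function of $y$, $W_\eps$ is $A(y,\omega)$-harmonic where $t_\eps>0$ and vanishes where $t_\eps<0$. At every point of differentiability of $\psi$ we have $t_\eps\to\langle\nabla t(X),y\rangle$ locally uniformly in $y$. Recall that $n=\nabla t/|\nabla t|$ and $dS=|\nabla t|\,dx'$.

\textit{Compactness.} Fix $R$ and put $h=(1+\ell)R\eps$. For small $\eps$ the points $X+\eps y$ with $y\in B_R$ lie in $\wt Q_r\cap\{|t|<h\}$. A given point lies within distance $\eps R$ of $X(x')$ for a set of $x'$ of measure at most $C(\eps R)^{d-1}$. Since $\tau$ preserves the measure, Theorem 3.1 gives
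$$
\int_{I_{r/2}}\E\int_{B_R}|\nabla_yW_\eps|^2\,dy\,dx'\le\frac{CR^{d-1}}\eps\,\E\int_{Q_r\cap\{t<h\}}|\nabla v_\eps|^2\,dx\le\frac{CR^d\kappa^2}r.
$$
The function $W_\eps$ vanishes in the cone $y_d<-\ell|y'|$, so it is bounded in $L_2(I_{r/2}\times\Xi;H^1(B_R))$. Choose a subsequence which converges weakly in all these spaces. Denote the limit by $W$, and put $W_{X(x')}=W(x',\cdot,\cdot)$. Lower semicontinuity gives (5.1). By (5.1) and the Fatou lemma, (2.2) holds for almost every $x$.

\textit{Property} (a). The indicator of $\{t_\eps<0\}$ tends almost everywhere to that of $\{\langle y,n(X)\rangle<0\}$. Hence $W$ vanishes on the latter set. Next, let $B$ be a closed ball with rational center and radius, and let $\varphi$ be a smooth function supported in $B$. For almost every $x'$ such that $B\subset\mathbb H_{n(X)}$, we have $t_\eps>0$ on $B$ for small $\eps$, and then $\int\langle A\nabla_yW_\eps,\nabla\varphi\rangle\,dy=0$. This relation passes to the weak limit. Countably many $B$ and $\varphi$ suffice to obtain (a).

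\textit{Property} (b). Let $z'\in\R^{d-1}$ and $z_\eps(x')=\eps^{-1}(X(x'+\eps z')-X(x'))$. These vectors are bounded and tend almost everywhere to $z(x')=(z',\langle\nabla\psi(x'),z'\rangle)$. By the definition of $W_\eps$,
$$
W_\eps(x'+\eps z',\cdot,\cdot)=U_{z_\eps(x')}W_\eps(x',\cdot,\cdot).
$$
Multiply by $\alpha(x')f(y,\omega)$ and integrate. Here $\alpha\in C_0^\infty(I_{r/2})$, and $f\in L_2(\R^d\times\Xi)$ has bounded support in $y$. We transfer the shifts to the test function. Both $\alpha(\cdot-\eps z')f$ and $\alpha U_{-z_\eps}f$ converge strongly. Therefore $W(x')=U_{z(x')}W(x')$ for almost every $x'$. The vectors $z(x')$ with rational $z'$ are dense in $n(X)^\perp$, and (b) follows.

\textit{Proof of} (5.2). Let $\theta$ and $\beta$ be as in Subsection 2.3. Since $(1-\theta(t/\eps))g^\eps\in H^1_0(Q_{2r})$, we have
$$
a_\eps[v_\eps,g^\eps]=a_\eps[v_\eps,\theta(t/\eps)g^\eps].
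$$
Denote the integration variable on the right by $\wt x$, and insert the factor
$$
1=\eps^{1-d}\int\beta\bigl((\wt x'-x')/\eps\bigr)\,dx'.
$$
For small $\eps$, only $x'\in I_{r/2}$ contribute. Substitute $\wt x=X(x')+\eps y$ and replace $\omega$ by $\tau_{-X/\eps}\omega$. We obtain
$$
\E\,a_\eps[v_\eps,g^\eps]=\int_{I_{r/2}}\int_{\R^d}\E\,\bigl\langle A\nabla_yW_\eps,\ \beta(y')\nabla_y\bigl(\theta(t_\eps)\,T_yg(X+\eps y)\bigr)\bigr\rangle\,dy\,dx'.
$$
The second factor is supported in a fixed ball with respect to $y$. The functions $\nabla_yt_\eps=(-\nabla\psi(x'+\eps y'),1)$ are bounded and tend to $\nabla t(X)$ in measure with respect to $(x',y)$. So the second factor converges strongly in $L_2$ to
$$
\beta(y')\nabla_y\bigl(\theta(|\nabla t(X)|\langle y,n\rangle)\,T_yg(X)\bigr),\qquad n=n(X).
$$
Thus we may pass to the limit. By (b), the limit integrand has the form $\beta(y')k(\langle y,n\rangle)$. We have $\int k(s)\,ds=-\I_n(W_X,g(X))$, because (2.3) does not depend on the cut-off function. Finally,
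$$
\int_{\R^d}\beta(y')k(\langle y,n\rangle)\,dy=|\nabla t(X)|\int k(s)\,ds.
$$
This proves (5.2). Taking a nonrandom $g=\varphi$, we get (5.3). $\ \bullet$

\smallskip\noindent\textbf{5.2. Existence.}
Take coordinates with $e_d=n$. By (1.1) for $A^0$, there is $c\in\R^m$ such that $(A^0(c\otimes n))n=q$ and $|c|\le\lambda^{-1}|q|$. Let $v_\eps$ be the $A^\eps$-harmonic function in the flat box $Q_2$ such that $v_\eps-cx_d\in H^1_0(Q_2)$. Then $\|\nabla v_\eps\|_{L_2(Q_2)}\le C|q|$. By Theorem 1.1, almost surely $v_\eps\to cx_d$ and $A^\eps\nabla v_\eps\to A^0(c\otimes n)$ weakly.

So Proposition 5.1 applies with $J=A^0(c\otimes n)$. By (5.3), $\Phi(W_x)=q$ for almost every $x$. Let $V_{n,q}$ be the average of $W_x$ over $\Sigma_{1/2}$. It belongs to $\mathcal S(n)$ and has mean flux $q$. Estimate (3.2) follows from (5.1).

\smallskip\noindent\textbf{5.3. Uniqueness.}
By (3.2), subtraction of $V_{n,q}$ preserves (2.2). Therefore uniqueness, and with it linearity in $q$, follows from the next lemma.

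\smallskip\noindent\textbf{Lemma 5.2.} \textit{Let $n$ be ergodic. If $W\in\mathcal S(n)$ satisfies} (2.2) \textit{and $\Phi(W)=0$, then $W=0$.}

\smallskip\noindent\textbf{Proof.}
We take $e_d=n$ and use flat boxes. By (2.2), there is a sequence $R_j\to\infty$ such that the functions $W_j(x)=R_j^{-1}W(R_jx)$ satisfy
$$
\sup_j\E Y_j<\infty,\qquad Y_j:=\sum_{k=0}^\infty2^{-k(d+1)}\int_{B_{2^k}}|\nabla W_j|^2\,dx.
$$
These functions are $A^{1/R_j}$-harmonic in bounded subsets of $\mathbb H_n$. Fix $h>0$ and put
$$
Z_j=R_j^{1-d}\int_{I_{R_j}\times(0,h)}|\nabla W|^2\,dy.
$$
By Theorem 3.1, for large $j$,
$$
Z_j\le hN_j\int_{Q_2}|\nabla W_j|^2\,dx,\qquad\E N_j\le C.
\eqno(5.4)
$$
Since $n$ is ergodic, the mean ergodic theorem for the shifts along $n^\perp$ gives
$$
Z_j\to2^{d-1}\int_0^h\E|\nabla W|^2\,dy_d\quad\text{in }L_1(\Xi).
\eqno(5.5)
$$

Let $\varphi(x)=\beta(x')\theta(x_d)c$, where $c\in\R^m$. The functions $\varphi(y/R_j)$ and $\beta(y'/R_j)\theta(y_d)c$ coincide on $\partial\mathbb H_n$. By the equation for $W$,
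$$
\int\langle A^{1/R_j}\nabla W_j,\nabla\varphi\rangle\,dx=R_j^{1-d}\int\bigl\langle A\nabla W,\nabla\bigl(\beta(y'/R_j)\theta(y_d)c\bigr)\bigr\rangle\,dy.
\eqno(5.6)
$$
On the right, the term containing $\nabla\beta$ is $O(R_j^{-1})$ in $L_1(\Xi)$. By the mean ergodic theorem, the other term tends in $L_1(\Xi)$ to $-\langle\Phi(W),c\rangle=0$.

Pass to a subsequence along which (5.5) holds almost surely and (5.6) tends to zero almost surely for all $c$. By the Fatou lemma, $\liminf_j(Y_j+N_j)<\infty$ almost surely. Fix $\omega$ for which these three facts and Theorem 1.1 hold. Choose a further subsequence along which $Y_j+N_j$ is bounded and $W_j\to W_\infty$ weakly in $H^1(B_R)$ for all $R$.

The limit vanishes outside $\mathbb H_n$, solves $\div A^0\nabla W_\infty=0$ in $\mathbb H_n$, and satisfies
$$
R^{-d}\int_{B_R}|\nabla W_\infty|^2\,dx\le C(\omega)R,\qquad R\ge1.
$$
By the boundary estimates for systems with constant coefficients, $|\nabla^2W_\infty|\le C(\omega)R^{-1/2}$ in $B_{R/2}\cap\mathbb H_n$. Hence $W_\infty=c_\infty x_d$ in $\mathbb H_n$ for some $c_\infty\in\R^m$. By Theorem 1.1, the left-hand side of (5.6) tends to $-\langle A^0(c_\infty\otimes n),c\otimes n\rangle$. This limit is zero for all $c$, so $c_\infty=0$.

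Thus $W_j\to0$ in $L_2(Q_3)$. By the Caccioppoli inequality, $\nabla W_j\to0$ in $L_2(Q_2)$. Now (5.4) shows that $Z_j\to0$ along our subsequence. So the nonrandom limit in (5.5) is zero. Since $h$ is arbitrary, $W=0$. $\ \bullet$

\smallskip\noindent\textbf{5.4. Completion of the proof.}
The bound for $[f]_n$ follows from (2.4) and (3.2). Let $n_k\to n$, where all these directions are ergodic. By (3.2), every subsequence of $V_{n_k,q}$ has a further subsequence converging weakly in all the spaces $L_2(\Xi;H^1(B_R))$. Its limit $V$ satisfies (3.2) and (a). Any $z\perp n$ is a limit of vectors $z_k\perp n_k$, so (b) follows from the strong continuity of $U_z$.

Write (2.3) as an integral over $\R^d$ with a fixed radial weight $\beta$ in the tangential variables. The factor multiplying $A\nabla W$ then depends continuously on $n$ in $L_2(\R^d\times\Xi)$. Hence $\I_{n_k}(V_{n_k,q},f)\to\I_n(V,f)$ for all $f\in\HH$. For constant $f$ this gives $\Phi(V)=q$, whence $V=V_{n,q}$. Therefore $[f]_{n_k}\to[f]_n$. $\ \bullet$

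\section*{\S 6. Proof of Theorem 3.3}

\noindent\textbf{6.1. Bounds for the solutions.}
In this section the constants may depend on $g$ and $\O$. If Condition 2.3 is assumed, $p$ denotes the exponent in it. Otherwise we put $p=2$. Let
$$
\gamma=\frac12+\frac{d-1}p.
$$
Under Condition 2.3 we have $\gamma<1$.

\smallskip\noindent\textbf{Lemma 6.1.} \textit{For every strictly interior subdomain $\O'$,}
$$
\limsup_{\eps\to0}\E\|u_\eps\|_{H^1(\O')}<\infty.
\eqno(6.1)
$$
\textit{Under Condition} 2.3 \textit{we also have}
$$
\E\|u_\eps\|_{L_2(\O_r)}\le Cr^{1-\gamma},\qquad\eps/c_0\le r\le r_0.
\eqno(6.2)
$$

\smallskip\noindent\textbf{Proof.}
Put $\phi_\eps=(1-\eps^{-1}\dist(x,\partial\O))_+\,g^\eps$. Let $\eps/c_0\le r\le r_0$. Denote by $u_{\eps,r}$ the $A^\eps$-harmonic function in $\O_r$ such that $u_{\eps,r}-\phi_\eps\in H^1_0(\O_r)$, extended by zero to the rest of $\O$. The difference $z=u_\eps-u_{\eps,r}$ belongs to $H^1_0(\O)$ and is $A^\eps$-harmonic in $\O_r$. Therefore,
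$$
a_\eps[z,z]=-a_\eps[u_{\eps,r},z]=-a_\eps[\phi_\eps,z].
$$
The last integral is taken over $\O_\eps$. Applying (4.5) with $h=\eps$, we get
$$
\|\nabla z\|^2_{L_2(\O)}\le C\sum_i\|\nabla\phi_\eps\|_{L_2(Q^i)}\,(N_i\eps/r)^{1/2}\,\|\nabla z\|_{L_2(\widehat Q^i)}.
$$
Put $Y_i=\eps r^{1-d}\|\nabla\phi_\eps\|^2_{L_2(Q^i)}$. Since the boxes $\widehat Q^i$ have bounded overlap,
$$
\|\nabla z\|^2_{L_2(\O)}\le Cr^{-1}\Bigl(\max_iY_i\Bigr)\,r^{d-1}\sum_iN_i.
\eqno(6.3)
$$

We claim that $\E Y_i^{p/2}\le C$. Indeed,
$$
|\nabla\phi_\eps|\le C\eps^{-1}\bigl(|g^\eps|+|(\nabla_xg)^\eps|+|(Dg)^\eps|\bigr),
$$
and $Q^i\cap\O_\eps$ is covered by $C(r/\eps)^{d-1}$ balls of radius $\eps$. For $p=2$ it remains to take the expectation. Under Condition 2.3 we use the majorant $G^\eps$ and the Minkowski inequality.

There are at most $Cr^{1-d}$ boxes, so $\E\max_iY_i\le Cr^{-2(d-1)/p}$. By (6.3) and the Cauchy inequality,
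$$
\E\|\nabla(u_\eps-u_{\eps,r})\|_{L_2(\O)}\le Cr^{-\gamma}.
\eqno(6.4)
$$
For a small fixed $r$ we have $u_{\eps,r}=0$ in $\O'$. Hence (6.4) implies (6.1).

Now let $\gamma<1$. We use the Friedrichs inequality
$$
\|w\|_{L_2(\O_r)}\le Cr\|\nabla w\|_{L_2(\O)},\qquad w\in H^1_0(\O).
\eqno(6.5)
$$
The function $u_{\eps,s}-u_{\eps,s/2}\in H^1_0(\O)$ vanishes outside $\O_s$. By (6.4) and (6.5),
$$
\E\|u_{\eps,s}-u_{\eps,s/2}\|_{L_2(\O)}\le Cs^{1-\gamma},\qquad2\eps/c_0\le s\le r_0.
$$
If $\eps/c_0\le s<2\eps/c_0$, then (6.5) and the energy inequality give
$$
\E\|u_{\eps,s}\|_{L_2(\O)}\le\E\|\phi_\eps\|_{L_2(\O)}+C\eps\,\E\|\nabla\phi_\eps\|_{L_2(\O)}\le C\eps^{1/2}.
$$
Summing over $s=r,r/2,\dots$, we obtain $\E\|u_{\eps,r}\|_{L_2(\O)}\le Cr^{1-\gamma}$. One more application of (6.4) and (6.5) yields (6.2). $\ \bullet$

\smallskip\noindent\textbf{6.2. The duality argument.}

\smallskip\noindent\textbf{Lemma 6.2.} \textit{For every $F\in C_0^\infty(\O)$ we have $\E|(u_\eps-u_0,F)_{L_2(\O)}|\to0$.}

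\smallskip\noindent\textbf{Proof.}
Both $u_\eps$ and $u_0$ depend linearly on $g$, and both are zero if $g$ vanishes near $\partial\O$. By a partition of unity, we may assume that $g$ has compact support in $\wt Q_{r/2}$, where $\O\cap\wt Q_{2r}=Q_{2r}$ and $F=0$ in $Q_{2r}$.

Let $v_\eps=\A_\eps^{-1}F$ and $v_0=(\A^0)^{-1}F$. Test the equation for $v_\eps$ with $u_\eps-g^\eps$. Since $a_\eps[v_\eps,u_\eps]=0$, we get
$$
(u_\eps,F)_{L_2(\O)}=-a_\eps[v_\eps,g^\eps].
\eqno(6.6)
$$

Let $s_\eps(\omega)$ be the sign of $(u_\eps-u_0,F)_{L_2(\O)}$. From an arbitrary sequence $\eps\to0$ choose a subsequence along which $\E s_\eps$ has a limit $\alpha$. The functions $s_\eps v_\eps$ belong to $\mathcal Z(A^\eps;Q_{2r})$, and their $H^1$-norms have a nonrandom bound. By Theorem 1.1, almost surely $A^\eps\nabla v_\eps\to A^0\nabla v_0$ weakly. This limit is nonrandom, so by dominated convergence
$$
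\E\bigl(A^\eps\nabla(s_\eps v_\eps)\bigr)\to\alpha A^0\nabla v_0\quad\text{weakly in }L_2(\O).
$$

Apply Proposition 5.1 to $s_\eps v_\eps$. Comparing (5.3) with (2.5), we find that $\Phi(W_x)=\alpha q_F(x)$ almost everywhere on $\Sigma_{r/2}$. By Condition 2.1 and Theorem 3.2, $W_x=\alpha V_{n(x),q_F(x)}$. Now (6.6), (5.2), (3.3), and (2.7) show that along a further subsequence
$$
\E\bigl(s_\eps\,(u_\eps,F)_{L_2(\O)}\bigr)\to\alpha\int_{\partial\O}\langle g^0,q_F\rangle\,dS=\alpha\,(u_0,F)_{L_2(\O)}.
$$
The quantity $\E(s_\eps\,(u_0,F)_{L_2(\O)})$ has the same limit. The difference of the two is $\E|(u_\eps-u_0,F)_{L_2(\O)}|$. $\ \bullet$

\smallskip\noindent\textbf{6.3. Completion of the proof.}
We may assume that $\O'$ has smooth boundary. The embedding $H^1(\O')\subset L_2(\O')$ is compact. Hence for every $\delta>0$ there are finitely many functions $F_k\in C_0^\infty(\O')$ such that
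$$
\|w\|_{L_2(\O')}\le\delta\|w\|_{H^1(\O')}+\sum_k|(w,F_k)_{L_2(\O')}|,\qquad w\in H^1(\O').
$$
Take $w=u_\eps-u_0$ and apply (6.1) and Lemma 6.2. Letting $\eps\to0$ and then $\delta\to0$, we obtain (3.5).

Under Condition 2.3, the result just proved and (6.2) give
$$
\limsup_{\eps\to0}\E\|u_\eps-u_0\|_{L_2(\O)}\le Cr^{1-\gamma}+\|u_0\|_{L_2(\O_r)},\qquad0<r\le r_0.
$$
The right-hand side tends to zero with $r$. $\ \bullet$

\section*{\S 7. The case of stationary correctors}

\noindent\textbf{7.1. The term of order $\eps$.}
We apply Theorem 3.3 to the Dirichlet problem with zero boundary data. The following assumption says that the corrector and the flux potential are stationary.

\smallskip\noindent\textbf{Condition 7.1.} \textit{There are random linear maps $\Lambda$ and $M_{lj}=-M_{jl}$ from $\R^{m\times d}$ to $\R^m$, with entries in $\HH$, such that $\E\Lambda=0$ and}
$$
A(\xi+D(\Lambda\xi))=A^0\xi+\sum_{l,j=1}^d(D_jM_{lj}\xi)\otimes e_l,\qquad\xi\in\R^{m\times d}.
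\eqno(7.1)
$$
\textit{Moreover, $\E\|\Lambda(\cdot,\omega)\|^p_{H^1(B_1)}<\infty$ for some $p>2(d-1)$.}

\smallskip
For example, this holds if $m=1$, $d\ge3$, and $A$ has a finite range of dependence; see [ArKuM, Chapters 4 and 6] and [GlO]. In that case the shifts are mixing on the probability space generated by $A$, so Condition 2.1 holds as well.

For $\eta=(\eta_1,\dots,\eta_d)$ with $\eta_j\in\R^{m\times d}$ we put
$$
\Theta\eta=\sum_jA\bigl((\Lambda\eta_j)\otimes e_j\bigr)-\sum_{l,j}(M_{lj}\eta_j)\otimes e_l.
$$
The constant tensor $\Theta^0$ is defined by $\langle\Theta^0\eta,\xi\rangle=\E\langle\Theta\eta,\xi+D(\Lambda\xi)\rangle$. We write $\nabla^2v=(\partial_1\nabla v,\dots,\partial_d\nabla v)$.

\smallskip\noindent\textbf{Theorem 7.2.} \textit{Suppose that Conditions} 2.1 \textit{and} 7.1 \textit{hold, $\partial\O\in C^\infty$, and $F\in C^\infty(\overline\O)$. Let $v_\eps=\A_\eps^{-1}F$ and $v_0=(\A^0)^{-1}F$. Let $v_1$ be the nonrandom solution of the problem}
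$$
-\div A^0\nabla v_1=\div\Theta^0\nabla^2v_0\ \text{ in }\O,\qquad v_1(x)=-[\Lambda\nabla v_0(x)]_{n(x)}\ \text{ on }\partial\O.
\eqno(7.2)
$$
\textit{Then}
$$
\E\,\|v_\eps-v_0-\eps\Lambda^\eps\nabla v_0-\eps v_1\|_{L_2(\O)}=o(\eps),\qquad\eps\to0.
\eqno(7.3)
$$

\smallskip\noindent\textbf{Proof.}
Extend $v_0$ to a function of class $C_0^\infty(\R^d)$. Then $g(x)=\Lambda\nabla v_0(x)$ satisfies Condition 2.3. Let $u_\eps$ and $u_0$ be the corresponding functions from Theorem 3.3. The solution of (7.2) is $v_1=z_0-u_0$, where $z_0\in H^1_0(\O)$ solves $\div(A^0\nabla z_0+\Theta^0\nabla^2v_0)=0$.

Put $\wt v_\eps=v_0+\eps\Lambda^\eps\nabla v_0$. By (7.1),
$$
A^\eps\nabla\wt v_\eps=A^0\nabla v_0+\eps\Theta^\eps\nabla^2v_0+\eps\sum_{l,j}\partial_j(M^\eps_{lj}\nabla v_0)\otimes e_l.
$$
The last sum is divergence free, since $M_{lj}=-M_{jl}$. Hence the function $z_\eps=\eps^{-1}(v_\eps-\wt v_\eps)+u_\eps$, which belongs to $H^1_0(\O)$, satisfies
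$$
\div J_\eps=0,\qquad J_\eps:=A^\eps\nabla z_\eps+\Theta^\eps\nabla^2v_0.
$$
In particular, $\|z_\eps\|_{H^1(\O)}\le C\|\Theta^\eps\|_{L_2(\O)}$. The right-hand side is bounded in $L_2(\Xi)$. By the ergodic theorem, it is also almost surely bounded as $\eps\to0$.

Fix a typical $\omega$, and let $z$ and $J$ be weak limits of $z_\eps$ and $J_\eps$ along a subsequence. Put $\xi_\eps=\xi+(D(\Lambda\xi))^\eps$. The field $\xi_\eps$ is a gradient and tends weakly to $\xi$. By (7.1), the field $A^\eps\xi_\eps$ is divergence free and tends weakly to $A^0\xi$. Consider the identity
$$
\langle J_\eps,\xi_\eps\rangle=\langle\nabla z_\eps,A^\eps\xi_\eps\rangle+\langle\Theta^\eps\nabla^2v_0,\xi_\eps\rangle.
$$
We apply the div-curl lemma to its first two terms and the ergodic theorem to the last one. This gives $J=A^0\nabla z+\Theta^0\nabla^2v_0$, and so $z=z_0$.

Thus $\|z_\eps-z_0\|_{L_2(\O)}\to0$ almost surely. By the bound in $L_2(\Xi)$, the convergence also holds in mean. It remains to use the identity
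$$
\eps^{-1}(v_\eps-\wt v_\eps)-v_1=(z_\eps-z_0)-(u_\eps-u_0)
$$
and Theorem 3.3. $\ \bullet$

\smallskip\noindent\textbf{7.2. Eigenvalues.}
In the periodic case, the role of the boundary layer in the first correction to the eigenvalues was studied in [MoV]. For random coefficients, the fluctuations of the eigenvalues were studied in [Du]. Theorem 7.2 identifies their deterministic shift of order $\eps$.

\smallskip\noindent\textbf{Theorem 7.3.} \textit{Suppose that Conditions} 2.1 \textit{and} 7.1 \textit{hold and $\partial\O\in C^\infty$. Let $\mu_0$ be a simple eigenvalue of $\A^0$ with normalized eigenfunction $v_0$. Let $\mu_\eps$ be the eigenvalue of $\A_\eps$ with the same number, and let $v_1$ solve} (7.2). \textit{Then}
$$
\eps^{-1}(\mu_\eps-\mu_0)\to-\mu_0\,(v_1,v_0)_{L_2(\O)}\quad\text{in probability.}
$$

\smallskip\noindent\textbf{Proof.}
By Theorem 1.1 and the compactness of the embedding $L_2(\O)\subset H^{-1}(\O)$, almost surely $\A_\eps^{-1}\to(\A^0)^{-1}$ in the operator norm in $L_2(\O)$. So almost surely $\mu_\eps\to\mu_0$, and the normalized eigenfunctions $w_\eps$, with suitable signs, tend to $v_0$ in $L_2(\O)$. Let $v_\eps=\mu_0\A_\eps^{-1}v_0$. Then
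$$
(\mu_0/\mu_\eps-1)\,(v_0,w_\eps)_{L_2(\O)}=(v_\eps-v_0,w_\eps)_{L_2(\O)}.
\eqno(7.4)
$$
By (7.3), the norm of $\eps^{-1}(v_\eps-v_0)$ in $L_2(\O)$ is bounded in mean. Since $\E\Lambda=0$, the ergodic theorem and (7.3) show that $\eps^{-1}(v_\eps-v_0,v_0)_{L_2(\O)}\to(v_1,v_0)_{L_2(\O)}$ in probability. Dividing (7.4) by $\eps$ and passing to the limit, we obtain the result. $\ \bullet$

\end{document}
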